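# The Balian–Low theorem without a lattice, and the centres of localized bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge2$. We determine which sequences $(\lambda_n)$ in phase space are the centres of an orthonormal or Riesz basis of $L^2(\mathbb R^d)$ with uniformly bounded $p$-th moments in time and frequency. They are exactly the sequences of upper Beurling density less than $1$ with $\sum(1+|\lambda_n|)^{-p}=\infty$. The main step is a sharp quantitative Balian–Low inequality that needs neither a lattice nor a common window. It gives the classical Balian–Low theorem for Gabor systems over arbitrary sets in every dimension. We also settle the endpoint case of the question whether localized Wannier bases force a non-periodic insulator to be Chern trivial.

## 1. Introduction

Write $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. For $\lambda=(a,b)\in\mathbb R^{2d}$ put $\pi(\lambda)f(x)=e^{2\pi ib\cdot x}f(x-a)$. Throughout, $\Lambda=(\lambda_n)=((a_n,b_n))$ is a sequence in $\mathbb R^{2d}$, with repetitions allowed. Its upper and lower Beurling densities are $D^+(\Lambda)$ and $D^-(\Lambda)$. The Gabor system $\mathcal G(g,\Lambda)$ is $(\pi(\lambda_n)g)$.

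A family $(f_n)$ is a *Riesz sequence* with bounds $0<A\le B$ if $A\sum|c_n|^2\le\|\sum c_nf_n\|^2\le B\sum|c_n|^2$. It is a *frame* with these bounds if $A\|f\|^2\le\sum|\langle f,f_n\rangle|^2\le B\|f\|^2$. A Riesz basis is both.

### 1.1. Known results

**General bases.** Bourgain [Bou] constructed an orthonormal basis of $L^2(\mathbb R)$ with bounded time and frequency dispersions. Shapiro asked which sequences of means and dispersions an orthonormal basis can have, and showed that they cannot all be bounded (see [JP]). Further obstructions are due to Powell [P], Jaming–Powell [JP] and Malinnikova [M]. Gröchenig and Malinnikova [GM], extending an argument of Steger, proved that a Riesz basis of $L^2(\mathbb R^d)$ can have uniformly bounded $p$-th moments for $p=2d$ but not for $p>2d$. These results do not say where the centres can lie when $2\le p\le 2d$. For example, they do not decide whether the centres can be $\mathbb Z^{2d}$.

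**Gabor systems.** The Balian–Low theorem says that $\|xg\|\,\|\xi\hat g\|=\infty$ if $\mathcal G(g,\mathbb Z^2)$ is a Riesz basis (see [Dau]). Gautam [G] proved a version with conjugate exponents. Nitzan and Olsen [NO1] proved the stronger bound
$$\int_{|x|>R}|g|^2+\int_{|\xi|>L}|\hat g|^2\ge \frac{C}{RL}\qquad(R,L\ge1),$$
and Temur [T] extended it to $\mathbb Z^{2d}$. These two refinements rest on the Zak transform.

The second-moment theorem holds for all lattices: Caragea and Pfander [CP] deduce this from [GHHK] and [LPV]. It also holds for orthonormal Gabor bases with $\Lambda=-\Lambda$ [GHHK, BCM]. For arbitrary $\Lambda$, the theorems of Ascensi–Feichtinger–Kaiblinger [AFK] and Gröchenig–Ortega-Cerdà–Romero [GOR] require the window to lie in the Feichtinger algebra. Finite second moments do not imply this.

### 1.2. The centres of localized bases

A *weight* is a nondecreasing function $w:[0,\infty)\to[1,\infty)$ with $w(2r)\le Cw(r)$. A weight has polynomial growth and satisfies $w(r+r')\le C(w(r)+w(r'))$. Put
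$$\|f\|_{w,(a,b)}^2=\int w(|x-a|)|f(x)|^2dx+\int w(|\xi-b|)|\hat f(\xi)|^2d\xi .$$
We call $(f_n)$ *$w$-localized at $\Lambda$* if $\sup_n\|f_n\|_{w,\lambda_n}<\infty$.

**Theorem A.** *Let $w$ be a weight with $\int_1^\infty w(r)r^{-3}dr=\infty$, for example $w(r)=1+r^p$ with $p\ge2$. The following are equivalent.*

1. *Some orthonormal basis of $L^2(\mathbb R^d)$ is $w$-localized at $\Lambda$.*
2. *Some Riesz basis of $L^2(\mathbb R^d)$ is $w$-localized at $\Lambda$.*
3. *$D^+(\Lambda)<1$ and $\sum_n 1/w(|\lambda_n|)=\infty$.*

For $w=1+r^2$ this answers Shapiro's question for bases with bounded dispersions, up to bounded displacement of the means. The theorem also gives the exact threshold in the Bourgain–Steger problem.

**Corollary 1.** *Let $w$ be any weight. A $w$-localized orthonormal (or Riesz) basis of $L^2(\mathbb R^d)$ exists if and only if $\int_1^\infty r^{2d-1}w(r)^{-1}dr=\infty$.*

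Thus the weight $1+r^{2d}\log^\beta(e+r)$, $\beta\ge0$, is possible exactly when $\beta\le1$.

### 1.3. The Balian–Low inequality

Call $(f_n)$ *concentrated at $\Lambda$* if it is bounded in $L^2$ and
$$\lim_{r\to\infty}\sup_n\Big(\int_{|x-a_n|>r}|f_n|^2+\int_{|\xi-b_n|>r}|\hat f_n|^2\Big)=0 .$$
Every Gabor system with window in $L^2$ is concentrated. Fix any coordinate $j\in\{1,\dots,d\}$ and put
$$\varepsilon_n(R,L)=\int_{|x_j-a_{n,j}|>R}|f_n|^2+\int_{|\xi_j-b_{n,j}|>L}|\hat f_n|^2 .$$

**Theorem B.** *There is an absolute constant $c\in(0,1)$ with the following property. Suppose that one of the following holds, with bounds $A,B$:*

- *(R) $(f_n)$ is a Riesz sequence concentrated at $\Lambda$, and $D=D^+(\Lambda)$;*
- *(F) $(f_n)=\mathcal G(g,\Lambda)$ is a frame, and $D=D^-(\Lambda)$.*

*Let $\Omega_k$ be cubes with $|\Omega_k|\to\infty$ and $\#\{n:\lambda_n\in\Omega_k\}/|\Omega_k|\to D$. Then for all $R,L>0$ with $RL\ge1$,*
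$$|D-1|+\liminf_{k\to\infty}\frac1{A|\Omega_k|}\sum_{\lambda_n\in\Omega_k}\varepsilon_n(R,L)\ \ge\ c\,\frac AB\,\frac1{RL}. \tag{1}$$

The order $1/(RL)$ is optimal for each pair $R,L$. Indeed, the orthonormal basis $\mathcal G(R^{-1/2}\mathbf 1_{[0,R]},R\mathbb Z\times R^{-1}\mathbb Z)$ has $\varepsilon_n(R,L)\le 1/(RL)$.

**Corollary 2.** *Let $\Lambda$ be arbitrary, and let $\mathcal G(g,\Lambda)$ be a Riesz sequence or a frame, with $A,B,D$ as above.*

*(a) For $RL\ge1$,*
$$|D-1|+\frac1A\Big(\int_{|x_j|>R}|g|^2+\int_{|\xi_j|>L}|\hat g|^2\Big)\ge\frac{cA}{2B\,RL}.$$

*(b) Suppose that $\int|x_j|^p|g|^2+\int|\xi_j|^q|\hat g|^2<\infty$ for one $j$ and one pair $1<p,q<\infty$ with $\frac1p+\frac1q=1$. Then $D^+(\Lambda)<1$ in the Riesz case and $D^-(\Lambda)>1$ in the frame case. In particular, $\mathcal G(g,\Lambda)$ is not a Riesz basis.*

*(c) If $g$ is a Schwartz function, then $B/A\ge c_g/|D-1|$, where $c_g>0$ depends only on $g$.*

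The case $p=q=2$ of (b) is the Balian–Low theorem for arbitrary sets. The rate in (c) is attained for $d=1$ by the Gaussian on square lattices [BGL].

For a unit vector $f$, let $\operatorname{Var}(f)$ be the minimum over $(a,b)$ of $\int|x-a|^2|f|^2+\int|\xi-b|^2|\hat f|^2$. The minimizer is the time-frequency mean of $f$. The next result describes the transition from Bourgain's theorem to the Balian–Low theorem.

**Theorem C.** *(a) For $0<D<1$, let $\mathcal V_d(D)$ be the infimum of $\sup_n\operatorname{Var}(f_n)$ over the orthonormal bases of $L^2(\mathbb R^d)$ whose means have upper density $D$. Then*
$$c_d\log\frac e{1-D}\le\mathcal V_d(D)\le C_d\log\frac e{1-D}.$$

*(b) Every orthonormal basis $f_1,\dots,f_N$ of the span of the first $N$ Hermite functions on $\mathbb R$ satisfies $\frac1N\sum\operatorname{Var}(f_n)\ge c'\log N$, with an absolute constant $c'>0$.*

For finite Gabor bases, an analogue of (b) is due to Nitzan and Olsen [NO2]. Our results on Wannier bases are stated in Section 7.

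**Method.** In a well-localized basis, the operators $e^{isx_j}$ and $e^{it\xi_j}$ are diagonal up to two errors. One error has small operator norm, and the other has Hilbert–Schmidt norm controlled by the tails $\varepsilon_n$. A winding number shows that the first error cannot account for the Weyl commutation relation. So the second error must be large.

For operators, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the operator, trace and Hilbert–Schmidt norms. Standard basis vectors are written $\mathbf e_n$.

## 2. Two operator lemmas

For a matrix $Z$ put
$$\nu(Z)=\inf_{Z'}\big(\operatorname{rank}Z'+\|Z-Z'\|_1\big).$$
Then $\nu$ is subadditive, and $\nu(Z)\le\min(\operatorname{rank}Z,\|Z\|_1)$. Moreover,
$$\nu(Z)=\|Z\|_1\quad\text{if }\|Z\|\le1. \tag{2}$$
Indeed, if $p$ is the orthogonal projection onto $\ker Z'$, then
$$\|Z\|_1\le\|Z(1-p)\|_1+\|(Z-Z')p\|_1\le\operatorname{rank}Z'+\|Z-Z'\|_1 .$$

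Fix $\delta=1/100$. Logarithms of matrices near $1$ are defined by the power series. The first lemma is a quantitative form of the winding-number argument of Kazhdan [K] and Exel–Loring [EL] for Voiculescu's almost commuting unitaries.

**Lemma 1.** *Let $u_0,v_0$ be commuting unitary matrices. Let*
$$u=u_0+y_1+h_1,\qquad v=v_0+y_2+h_2,\qquad\|y_i\|\le\delta,$$
*and let $z$ be a matrix with $\|z-1\|\le\delta$. Then, with $C_0=4\delta^{-2}$,*
$$|\operatorname{tr}\log z|\le C_0\big(\nu(uv-zvu)+\|h_1\|_2^2+\|h_2\|_2^2\big).$$

*Proof.* By the singular value decomposition, $h_i=h_i'+h_i''$ with $\|h_i'\|\le\delta$ and $\operatorname{rank}h_i''\le\delta^{-2}\|h_i\|_2^2$. For $0\le\theta\le1$ put
$$u_\theta=u_0+\theta(y_1+h_1'),\qquad v_\theta=v_0+\theta(y_2+h_2'),\qquad z_\theta=e^{\theta\log z}.$$
These lie within $2\delta$ of $u_0$, $v_0$ and $1$ respectively. Hence $u_\theta v_\theta$ and $z_\theta v_\theta u_\theta$ both lie within $1/10$ of the unitary $u_0v_0$. So
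$$W_\theta=u_\theta v_\theta(z_\theta v_\theta u_\theta)^{-1}$$
satisfies $\|W_\theta-1\|\le1/4$.

Since $\det W_\theta=e^{-\theta\operatorname{tr}\log z}$, the continuous function $\operatorname{tr}\log W_\theta+\theta\operatorname{tr}\log z$ takes values in $2\pi i\mathbb Z$. It vanishes at $\theta=0$, hence also at $\theta=1$. By the power series and (2),
$$|\operatorname{tr}\log z|=|\operatorname{tr}\log W_1|\le\tfrac43\|W_1-1\|_1\le2\|u_1v_1-zv_1u_1\|_1=2\nu(u_1v_1-zv_1u_1).$$
Finally, $u=u_1+h_1''$ and $v=v_1+h_2''$. So $u_1v_1-zv_1u_1$ differs from $uv-zvu$ by a matrix of rank at most $2\operatorname{rank}h_1''+2\operatorname{rank}h_2''$. ∎

**Lemma 2.** *Let $X$ be a self-adjoint operator on a Hilbert space $\mathcal H$. Let $T:\mathbb C^N\to\mathcal H$ be given by $T\mathbf e_n=f_n$, and let $\alpha_1,\dots,\alpha_N$ be real. If $s,R>0$ and $sR\le1$, then*
$$e^{isX}T-T\operatorname{diag}(e^{is\alpha_n})=E+H,$$
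*where*
$$\|E\|\le2sR\|T\|,\qquad\|H\|_2^2\le4\sum_n\|\mathbf 1_{\{|X-\alpha_n|>R\}}f_n\|^2 .$$

*Proof.* The triangle wave
$$\psi(y)=\frac{8R}{\pi^2}\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^2}\sin\frac{(2k+1)\pi y}{2R}$$
equals $y$ on $[-R,R]$, and its Fourier coefficients have $\ell^1$ norm $R$. This norm is submultiplicative, so
$$e^{is\psi(y)}-1=\sum_kc_ke^{i\omega_ky},\qquad \omega_k\in\mathbb R,\qquad\sum|c_k|\le e^{sR}-1\le2sR.$$
Put $E=\sum_kc_k\,e^{i\omega_kX}\,T\operatorname{diag}(e^{i(s-\omega_k)\alpha_n})$. Then $\|E\|\le2sR\|T\|$, and the remainder $H$ satisfies
$$H\mathbf e_n=e^{is\alpha_n}\big(e^{is(X-\alpha_n)}-e^{is\psi(X-\alpha_n)}\big)f_n .$$
The function $e^{isy}-e^{is\psi(y)}$ vanishes on $[-R,R]$ and has modulus at most $2$. ∎

## 3. Counting states

This section is a variant of the trace arguments in [RS, M, GM].

Let $\phi(x)=2^{d/4}e^{-\pi|x|^2}$ and $\rho_f(z)=|\langle f,\pi(z)\phi\rangle|^2$. The function $\rho_f$ has integral $\|f\|^2$, and its marginals are $|f|^2*\phi^2$ and $|\hat f|^2*\phi^2$. Therefore
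$$\int_{|z-(a,b)|>3r}\rho_f\le\int_{|x-a|>r}|f|^2+\int_{|\xi-b|>r}|\hat f|^2+2\|f\|^2\int_{|x|>r}\phi^2. \tag{3}$$

Let $\Omega\subset\mathbb R^{2d}$ run through a sequence of cubes of side $\ell\to\infty$. Define $K_\Omega$ by $\langle K_\Omega f,f\rangle=\int_\Omega\rho_f$. Then $0\le K_\Omega\le1$, $\operatorname{tr}K_\Omega=|\Omega|$, and
$$\operatorname{tr}(K_\Omega-K_\Omega^2)=\int_\Omega\int_{\Omega^c}e^{-\pi|z-z'|^2}dz'\,dz=o(|\Omega|).$$
Let $\Pi=\mathbf 1_{[1/2,1]}(K_\Omega)$ and $M=\operatorname{rank}\Pi$. On $[0,1]$ we have $|\mathbf 1_{[1/2,1]}(y)-y|\le2y(1-y)$. Hence
$$M=|\Omega|+o(|\Omega|),\qquad\Pi\le2K_\Omega,\qquad1-\Pi\le2(1-K_\Omega). \tag{4}$$
Put $F=\{n:\lambda_n\in\Omega\}$ and $N=\#F$. Define $T:\mathbb C^F\to L^2$ by $T\mathbf e_n=f_n$.

**Lemma 3.** *Assume (R) or (F).*

*(a) The number of $\lambda_n$ in a unit cube is uniformly bounded. In particular, $N=O(|\Omega|)$.*

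*(b) If $(h_n)$ is any family concentrated at $\Lambda$, then $\sum_{n\in F}\|(1-\Pi)h_n\|^2=o(|\Omega|)$.*

*(c) In case (F),*
$$\sum_{n\notin F}\|\Pi f_n\|^2=o(|\Omega|). \tag{5}$$
*This also holds if $(f_n)$ is $w$-localized at $\Lambda$, $\sum1/w(|\lambda_n|)<\infty$, and the cubes are centred at $0$.*

*Proof.* (a) By (3), there is $r$ such that $\int_{|z-\lambda_n|\le r}\rho_{f_n}\ge\frac12\inf_m\|f_m\|^2>0$ for all $n$. Also $\sum_n\rho_{f_n}\le B$ pointwise. Integrate the latter inequality over the $r$-neighbourhood of a unit cube.

(b) By (a), only $o(|\Omega|)$ of the $\lambda_n$ lie within $\sqrt\ell$ of $\partial\Omega$. For the other $n\in F$, (3) and (4) give $\|(1-\Pi)h_n\|^2\le2\int_{\Omega^c}\rho_{h_n}=o(1)$, uniformly in $n$.

(c) By (4), it suffices to estimate $\sum_{n\notin F}\int_\Omega\rho_{f_n}$. In case (F) this sum equals
$$\int\rho_g(y)\,\#\{n:\lambda_n\in(\Omega-y)\setminus\Omega\}\,dy .$$
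The count is $O(|\Omega|)$ uniformly in $y$, and $o(|\Omega|)$ for each fixed $y$. Dominated convergence gives (5).

In the second case, the indices $n\notin F$ with $|\lambda_n|\le2d\ell$ are $O(|\Omega|)$ in number. As in (b), they contribute $o(|\Omega|)$. If $|\lambda_n|>2d\ell$, then $|z-\lambda_n|>|\lambda_n|/2$ on $\Omega$. By (3) and Chebyshev's inequality, $\int_\Omega\rho_{f_n}\le C/w(|\lambda_n|)$. So these indices contribute $O(1)$. ∎

Let $m$ be the number of singular values of $\Pi T$ that are at least $\sqrt A/2$. Clearly $m\le\min(M,N)$.

**Lemma 4.** *In case (R), $N-m=o(|\Omega|)$. If $(f_n)$ is a frame with lower bound $A$ and (5) holds, then $M-m=o(|\Omega|)$.*

*Proof.* On a subspace of $\mathbb C^F$ of dimension $N-m$ we have $\|\Pi Tx\|^2\le\frac A4\|x\|^2$. In case (R) it follows that $\|(1-\Pi)Tx\|^2\ge\frac{3A}4\|x\|^2$ there. Thus, by Lemma 3(b),
$$\tfrac{3A}4(N-m)\le\|(1-\Pi)T\|_2^2=o(|\Omega|).$$
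Similarly, on a subspace of $\operatorname{Ran}\Pi$ of dimension $M-m$ we have $\sum_{n\in F}|\langle f,f_n\rangle|^2\le\frac A4\|f\|^2$. Summing the lower frame inequality over an orthonormal basis of this subspace gives $\frac{3A}4(M-m)\le\sum_{n\notin F}\|\Pi f_n\|^2$. ∎

In particular, we recover the known inequalities $D\le1$ in case (R) and $D\ge1$ in case (F). In both cases $\min(M,N)-m=o(|\Omega|)$. So, along the cubes of Theorem B,
$$(N-m)+(M-m)=|D-1|\,|\Omega|+o(|\Omega|). \tag{6}$$

## 4. Proof of Theorem B and Corollary 2

Let $X$ be multiplication by $x_j$, and let $Y=(2\pi i)^{-1}\partial_j$. For $s,t>0$ put
$$U=e^{isX},\quad V=e^{itY},\quad u_0=\operatorname{diag}(e^{isa_{n,j}})_{n\in F},\quad v_0=\operatorname{diag}(e^{itb_{n,j}})_{n\in F}.$$
Then $UV=\zeta VU$ with $\zeta=e^{-ist/2\pi}$, while $u_0$ and $v_0$ commute.

**Proposition 5.** *In the setting of Theorem B, fix $s,t>0$ with $st\le\delta$. Suppose that for each cube $\Omega=\Omega_k$,*
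$$UT-Tu_0=E_1+H_1,\qquad VT-Tv_0=E_2+H_2,\qquad\|E_i\|\le\delta\sqrt A/2 .$$
*Then, with an absolute constant $C$,*
$$st\le C\Big(|D-1|+\liminf_k\frac{\|H_1\|_2^2+\|H_2\|_2^2}{A|\Omega_k|}\Big).$$

*Proof.* Take a singular value decomposition $\Pi T=\sum_i\sigma_i\langle\cdot,p_i\rangle q_i$, with $q_i\in\operatorname{Ran}\Pi$. Define $S:L^2\to\mathbb C^F$ by
$$S=\sum_{\sigma_i\ge\sqrt A/2}\sigma_i^{-1}\langle\cdot,q_i\rangle p_i .$$
Then $\|S\|\le2/\sqrt A$. Both $ST$ and $Q=\Pi TS$ are orthogonal projections of rank $m$, and $Q\le\Pi$.

Put $u=SUT$ and $v=SVT$. Then
$$u=u_0+SE_1+h_1,\qquad h_1=SH_1-(1-ST)u_0 .$$
Here $\|SE_1\|\le\delta$ and $\|h_1\|_2^2\le8\|H_1\|_2^2/A+2(N-m)$. The matrix $v$ has the same kind of decomposition.

Since $UV=\zeta VU$,
$$uv-\zeta vu=SU(TS-1)VT-\zeta\,SV(TS-1)UT .$$
Substitute
$$TS-1=(1-\Pi)TS-(1-\Pi)-(\Pi-Q).$$
The two terms containing $\Pi-Q$ have total rank at most $2(M-m)$.

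Each of the other four terms is a product of uniformly bounded operators with one of $(1-\Pi)T$, $(1-\Pi)UT$, $(1-\Pi)VT$. The families $(f_n)$, $(Uf_n)$ and $(Vf_n)$ are concentrated at $\Lambda$, because $U$ and $V$ are fixed time-frequency shifts. By Lemma 3(b), these four terms have Hilbert–Schmidt norm $o(|\Omega|^{1/2})$. They are $N\times N$ matrices with $N=O(|\Omega|)$, so their trace norms are $o(|\Omega|)$. Thus
$$\nu(uv-\zeta vu)\le2(M-m)+o(|\Omega|).$$

Lemma 1 with $z=\zeta\cdot1$, together with (6), gives
$$\frac{Nst}{2\pi}\le C_0\Big(2|D-1|\,|\Omega|+\frac8A\big(\|H_1\|_2^2+\|H_2\|_2^2\big)\Big)+o(|\Omega|).$$
Divide by $|\Omega|$, pass to the lower limit, and use $st\le st\,D+|D-1|$. ∎

**Proof of Theorem B.** We have $\|T\|\le\sqrt B$. Take
$$s=\frac{\delta}{4R}\sqrt{A/B},\qquad t=\frac\delta{4L}\sqrt{A/B}.$$
Lemma 2, applied to $X$ and to $Y$, gives the decompositions required in Proposition 5, with
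$$\|H_1\|_2^2+\|H_2\|_2^2\le4\sum_{n\in F}\varepsilon_n(R,L).$$
Since $st=\delta^2A/(16B\,RL)\le\delta$, inequality (1) follows. ∎

**Proof of Corollary 2.** (a) For a Gabor system, $\varepsilon_n$ does not depend on $n$. So (a) follows from (1) when $D\le2$, and it is trivial when $D>2$.

(b) Take $R=r^{1/p}$ and $L=r^{1/q}$. Then $RL=r$, and the two tail integrals are $o(1/r)$ as $r\to\infty$. So (a) excludes $D=1$. The density inequalities after Lemma 4 give the strict inequalities. A Riesz basis would satisfy both of them, contradicting $D^-\le D^+$.

(c) The proof of Lemma 3(a) shows that a unit cube contains at most $C_gB$ of the $\lambda_n$. The operator $XT-T\operatorname{diag}(a_{n,j})$ sends $\mathbf e_n$ to $\pi(\lambda_n)Xg$. By the Schur test for the Gram matrix of these vectors, its norm is at most $C_g'\sqrt B$. Differentiating $e^{isX}T\operatorname{diag}(e^{-isa_{n,j}})$ in $s$ gives $\|UT-Tu_0\|\le C_g's\sqrt B$. The same argument applies to $V$. Now use Proposition 5 with $H_1=H_2=0$ and with $s=t$ a sufficiently small multiple of $\sqrt{A/B}$. ∎

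## 5. Constructions

### 5.1. Orthonormalized Gaussians

**Lemma 6.** *For each $\alpha>1$ there is a Schwartz function $g$ on $\mathbb R$ such that $\mathcal G(g,\alpha\mathbb Z^2)$ is orthonormal and*
$$\|xg\|^2+\|\xi\hat g\|^2\le C\log\frac e{1-\alpha^{-2}},$$
*where $C$ is absolute.*

*Proof.* Let $\Gamma=\alpha\mathbb Z^2$. For a Schwartz function $h$, define the bounded operator $T_h:\ell^2(\Gamma)\to L^2$ by $T_h\mathbf e_\gamma=\pi(\gamma)h$. We use two published facts.

- Since $\alpha>1$, $\mathcal G(\phi,\Gamma)$ is a Riesz sequence [SW].
- For each $p>2$, the matrices on $\Gamma$ with entries $O((1+|\gamma-\gamma'|)^{-p})$ form an inverse-closed Banach algebra of operators on $\ell^2(\Gamma)$ [J].

By the holomorphic functional calculus, $G=(T_\phi^*T_\phi)^{1/2}$ and $G^{-1}$ have rapid off-diagonal decay.

Write $\pi(\gamma)\pi(\gamma')=\kappa(\gamma,\gamma')\pi(\gamma+\gamma')$, and define unitaries by $S_\gamma\mathbf e_{\gamma'}=\kappa(\gamma,\gamma')\mathbf e_{\gamma+\gamma'}$. Then $\pi(\gamma)T_h=T_hS_\gamma$, so $G$ commutes with every $S_\gamma$. The isometry $W=T_\phi G^{-1}$ therefore equals $T_g$, where $g=W\mathbf e_0$ is a Schwartz function. This proves orthonormality.

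On the commutant of the $S_\gamma$, the functional $\tau(Z)=\langle Z\mathbf e_0,\mathbf e_0\rangle$ is a trace. Indeed, for $Z,Z'$ in the commutant, $Z_{0,\gamma}Z'_{\gamma,0}=Z'_{0,-\gamma}Z_{-\gamma,0}$.

Let $\mathbf a$ be multiplication by the first coordinate of $\gamma$. On rapidly decreasing sequences, $T_{xh}=XT_h-T_h\mathbf a$. From $T_\phi=WG$ we get
$$T_{x\phi}=T_{xg}G+W[\mathbf a,G]. \tag{7}$$
The operator $K=W^*T_{xg}=W^*XW-\mathbf a$ is bounded and self-adjoint, and it lies in the commutant. The operator $[\mathbf a,G]$ is skew-adjoint. So (7) gives
$$Z:=W^*T_{x\phi}+T_{x\phi}^*W=KG+GK .$$
Since $\tau(KGKG^{-1})=\tau(G^{-1/2}KGKG^{-1/2})\ge0$,
$$\|K\mathbf e_0\|^2=\tau(K^2)\le\tau(KZG^{-1})\le\|K\mathbf e_0\|\,\|Z\|\,\|G^{-1}\mathbf e_0\| .$$
Here $K\mathbf e_0=W^*(xg)$. Also, by (7),
$$(1-WW^*)(xg)=(1-WW^*)T_{x\phi}G^{-1}\mathbf e_0 .$$
By the Schur test, $\|T_{x\phi}\|$ is bounded uniformly in $\alpha>1$. Hence $\|xg\|\le C\|G^{-1}\mathbf e_0\|$. The same argument with $Y$ in place of $X$ bounds $\|\xi\hat g\|$.

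It remains to estimate $\|G^{-1}\mathbf e_0\|$. If $T_\phi^*h=\mathbf e_0$, then $G^{-1}\mathbf e_0=W^*h$, so $\|G^{-1}\mathbf e_0\|\le\|h\|$. Under the Bargmann transform, such functions $h$ correspond to entire functions $\Phi$ with $\Phi(0)=1$ that vanish on the rest of $\alpha(\mathbb Z+i\mathbb Z)$, and $\|h\|^2=\int_{\mathbb C}|\Phi|^2e^{-\pi|z|^2}$.

Take $\Phi(z)=\sigma(z/\alpha)/(z/\alpha)$, where $\sigma$ is the Weierstrass sigma function of $\mathbb Z+i\mathbb Z$. The function $|\sigma(z)|e^{-\pi|z|^2/2}$ is doubly periodic, so
$$\|h\|^2\le C\int_{\mathbb C}\min(1,\alpha^2|z|^{-2})\,e^{-\pi(1-\alpha^{-2})|z|^2}\le C'\log\frac e{1-\alpha^{-2}}.\qquad∎$$

### 5.2. Completing a system without adding vectors

The next lemma uses Bourgain's idea [Bou] of spreading one missing vector over many basis vectors. As in the endpoint construction of [M], each missing vector is absorbed in many small steps.

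**Lemma 7.** *Let $w$ be an unbounded weight, and let $\Gamma\subset\alpha\mathbb Z^{2d}$ satisfy $\sum_{\gamma\in\Gamma}1/w(|\gamma|)=\infty$. Let $g$ be a Schwartz function such that the vectors $g_\gamma=\pi(\gamma)g$, $\gamma\in\Gamma$, are orthonormal. Then for every $\epsilon>0$ there is an orthonormal basis $(f_\gamma)_{\gamma\in\Gamma}$ of $L^2(\mathbb R^d)$ with $\|f_\gamma-g_\gamma\|_{w,\gamma}\le\epsilon$ for all $\gamma$.*

*Proof.* **Setup.** For $k\ge1$ let
$$\Gamma_k=\{\gamma\in\Gamma:2^{k-1}\le1+|\gamma|<2^k\},\qquad N_k=\#\Gamma_k,\qquad w_k=w(2^k).$$
From now on, $k$ runs only over indices with $N_k>0$. The hypothesis gives $\sum N_k/w_k=\infty$. For $0<\eta<1$ put
$$s_k=\big(\eta\min(1,N_k/w_k)\big)^{1/2},\qquad c_k=(1-s_k^2)^{1/2}.$$
Then $\sum s_k^2=\infty$. The constants $C$ below depend only on $g,w,\alpha,d$.

If $f$ is a linear combination of the $g_\gamma$ with $|\gamma|\le2^k$, then
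$$\|f\|_{w,0}^2\le Cw_k\|f\|^2. \tag{8}$$
Indeed, $w(|x|)\le Cw_k$ for $|x|\le2^{k+1}$. For $|x|>2^{k+1}$, Cauchy–Schwarz gives $|f(x)|^2\le C_p\|f\|^2|x|^{2d-p}$ for every $p$. The same estimates hold for $\hat f$.

Also, for any $f$ and any $\gamma\in\Gamma_k$,
$$\|f\|_{w,\gamma}^2\le C\big(\|f\|_{w,0}^2+w_k\|f\|^2\big). \tag{9}$$

Put $p_k=N_k^{-1/2}\sum_{\gamma\in\Gamma_k}g_\gamma$, and define
$$\mathcal K_0=\{g_\gamma:\gamma\in\Gamma\}^\perp,\qquad\mathcal K_m=\mathcal K_0\oplus\operatorname{span}\{p_k:k\le m\},\qquad\mathcal K=\overline{\textstyle\bigcup_m\mathcal K_m}.$$
The projection $f\mapsto f-\sum\langle f,g_\gamma\rangle g_\gamma$ onto $\mathcal K_0$ preserves the Schwartz class. So there is a sequence $(y_i)$ of Schwartz functions in $\bigcup_m\mathcal K_m$ that is dense in $\mathcal K$. We may assume that each term occurs infinitely often.

**A new basis of $\mathcal K$.** We construct an orthonormal basis $(q_k)$ of $\mathcal K$ such that
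$$\|q_k-p_k\|_{w,\gamma}^2\le C\eta N_k\qquad(\gamma\in\Gamma_k). \tag{10}$$

At the start of stage $i$ we have an integer $m$ and orthonormal Schwartz functions $q_k\in\mathcal K_m$, $k\le m$. Initially $m=0$. By *padding* we mean increasing $m$ and setting $q_k=p_k$ for the new indices.

Pad until $m\ge i$ and $y_i\in\mathcal K_m$. If $y_i$ lies in the span of the $q_k$, the stage is finished. Otherwise write its component orthogonal to that span as $\beta h$, where $\beta>0$ and $h\in\mathcal K_m$ is a unit Schwartz function. Pad again until $\|h\|_{w,0}^2\le w(2^m)$. The vector $h$ is still orthogonal to all the $q_k$.

Now start with $h'=h$. For successive $k>m$, set
$$q_k=c_kp_k+s_kh',\qquad\text{and then replace }h'\text{ by }c_kh'-s_kp_k .$$
Each step is a rotation of the orthonormal pair $p_k,h'$. So the $q_k$ and the current $h'$ remain orthonormal, and their span contains $h$. Moreover, $\langle h,h'\rangle$ is the product of the $c_k$ used in this stage, and this product tends to $0$. After finitely many steps, $y_i$ is therefore within $1/i$ of the span of the $q_k$. This ends stage $i$.

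At step $k$, the vector $h'$ is a combination of $h$ and earlier $p_l$, with coefficient vector of norm $1$. By (8), $\|h'\|_{w,0}^2\le Cw_k$ and $\|p_k\|_{w,0}^2\le Cw_k$. Since $1-c_k\le s_k$, (9) gives
$$\|q_k-p_k\|_{w,\gamma}^2\le Cs_k^2w_k\le C\eta N_k ,$$
which is (10). The closed span of the $q_k$ contains every $y_i$, so it equals $\mathcal K$.

**Conclusion.** The closed span of the $g_\gamma$ is $\mathcal K^\perp\oplus\overline{\operatorname{span}}\{p_k\}$. The map that fixes $\mathcal K^\perp$ and sends each $p_k$ to $q_k$ is a unitary from this span onto $L^2$. For $\gamma\in\Gamma_k$ it sends $g_\gamma$ to
$$f_\gamma=g_\gamma+N_k^{-1/2}(q_k-p_k).$$
By (10), $\|f_\gamma-g_\gamma\|_{w,\gamma}^2\le C\eta$. Choose $\eta$ small. ∎

## 6. Proofs of Theorem A, Corollary 1 and Theorem C

Let $(f_n)$ be a Riesz sequence that is $w$-localized at $\Lambda$, where $w$ is unbounded. Then it is concentrated at $\Lambda$, so $D=D^+(\Lambda)\le1$. Put $J=\sup_n\|f_n\|^2_{w,\lambda_n}$ and $w_i=w(2^i)$. Since $\sum_{i\ge1}(w_i-w_{i-1})\mathbf 1_{\{r>2^i\}}\le w(r)$, we have
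$$\sum_{i\ge1}(w_i-w_{i-1})\,\varepsilon_n(2^i,2^i)\le J\quad\text{for all }n.$$
The cubes in Theorem B do not depend on $R$ and $L$. Averaging over them gives, for every $I$,
$$\frac JA\ \ge\ \sum_{i=1}^I(w_i-w_{i-1})\Big(c\,\frac AB\,4^{-i}-(1-D)\Big). \tag{11}$$

**Proof of Theorem A.** The hypothesis on $w$ implies that $w$ is unbounded and that $\sum w_i4^{-i}=\infty$. The implication 1 ⇒ 2 is trivial.

*2 ⇒ 3.* We have
$$\sum_{i=1}^I(w_i-w_{i-1})4^{-i}\ge\tfrac34\sum_{i=1}^Iw_i4^{-i}-\tfrac14w_0\longrightarrow\infty .$$
So (11) excludes $D=1$, and $D^+(\Lambda)<1$.

Suppose that $\sum1/w(|\lambda_n|)<\infty$. By Lemma 3(c), (5) holds for cubes centred at $0$. A Riesz basis is a frame, so Lemma 4 and (4) give $N\ge m=|\Omega|-o(|\Omega|)$. Hence $D^+(\Lambda)\ge1$, a contradiction.

*3 ⇒ 1.* Choose $\alpha>1$ with $D^+(\Lambda)<\alpha^{-2d}$. For a large integer $l$, every half-open cube of side $l\alpha$ contains at most $l^{2d}$ of the $\lambda_n$. It contains exactly $l^{2d}$ points of $\alpha\mathbb Z^{2d}$. Tiling by such cubes gives distinct points $\gamma_n\in\alpha\mathbb Z^{2d}$ with $\sup|\gamma_n-\lambda_n|<\infty$.

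A bounded displacement affects neither the divergence of the series nor $w$-localization. Apply Lemma 7 with $\Gamma=\{\gamma_n\}$, taking as window the $d$-fold tensor power of the function from Lemma 6. ∎

**Proof of Corollary 1.** Suppose first that Theorem A applies to $w$. If the integral in the corollary diverges, take $\Lambda=2\mathbb Z^{2d}$. If it converges, then $\sum1/w(|\lambda_n|)<\infty$ for every $\Lambda$ of finite upper density, so no basis exists.

If Theorem A does not apply, then $w(r)\le C(1+r^2)$ by monotonicity. In this case the integral diverges, and a basis for the weight $1+r^2$ is also $w$-localized. ∎

**Proof of Theorem C.** (a) Take $w=1+r^2$ and let $\lambda_n$ be the means. Then (11) gives
$$2+\sup_n\operatorname{Var}(f_n)\ge\tfrac34cI-4^I(1-D).$$
Choose $I=\lfloor\log_4\frac1{1-D}\rfloor$. Together with Heisenberg's inequality $\operatorname{Var}(f)\ge d/2\pi$, this gives the lower bound.

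For the upper bound, take $\alpha=D^{-1/2d}$, so that $1-\alpha^{-2}\ge(1-D)/d$. Apply Lemma 7 with $\Gamma=\alpha\mathbb Z^{2d}$, $\epsilon=1$, and the tensor power of the window from Lemma 6. The resulting basis has the required variance bound. Its means are a bounded displacement of $\Gamma$, so they have density $D$.

(b) Let $T\mathbf e_n=f_n$ and $Q=TT^*$, and let $\lambda_n$ be the means. By the Hermite recurrence, $[Q,X]$ and $[Q,Y]$ each have two nonzero singular values, both equal to $\sqrt{N/4\pi}$. Take $R\ge1$ and $s=t=\delta/2R$ in the notation of Section 4. Duhamel's formula gives $\|[Q,U]\|_1,\ \|[Q,V]\|_1\le s\sqrt N$.

For $u=T^*UT$ and $v=T^*VT$ we have
$$uv-\zeta vu=T^*U(Q-1)VT-\zeta T^*V(Q-1)UT,$$
which has trace norm at most $2s\sqrt N$. Lemmas 1 and 2 give
$$\frac{Ns^2}{2\pi}\le C_0\Big(2s\sqrt N+4\sum_n\varepsilon_n(R,R)\Big).$$
So $\frac1N\sum\varepsilon_n(R,R)\ge c_1R^{-2}$ for $1\le R\le c_1\sqrt N$, with an absolute $c_1>0$. Now use $\operatorname{Var}(f_n)=\int_0^\infty2R\,\varepsilon_n(R,R)\,dR$. Heisenberg's inequality covers bounded $N$. ∎

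## 7. Wannier bases of non-periodic insulators

Let $P$ be an orthogonal projection on $L^2(\mathbb R^2)$ whose kernel satisfies $|P(x,y)|\le Ce^{-\beta|x-y|}$ for some $\beta>0$. Let $X_1,X_2$ be the position operators, and let $\chi$ be the indicator of $\Omega=[-\ell,\ell)^2$. We assume that the *Chern character*
$$\operatorname{Ch}(P)=\lim_{\ell\to\infty}\frac{2\pi i}{|\Omega|}\operatorname{tr}(\chi\,\mathcal C\,\chi),\qquad\mathcal C=P\big[[X_1,P],[X_2,P]\big]P,$$
exists.

For periodic systems, a periodic Wannier basis with finite second moments forces $\operatorname{Ch}(P)=0$ [MPPT]. Marcelli, Moscolari and Panati [MMP] considered general $P$ and orthonormal bases of $\operatorname{Ran}P$ with uniformly bounded $p$-th moments about uniformly discrete centres. They proved $\operatorname{Ch}(P)=0$ for $p>8$, and Lu and Stubbs [LS] proved it for $p>2$. The endpoint $p=2$ is posed as an open problem in [MMP]. For lattice models, Bols [Bol] has shown that exponentially localized bases exist exactly when the Chern number vanishes. The link between Wannier functions and almost commuting matrices goes back to Hastings and Loring [HL].

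We show that the endpoint statement is false in general, and true when there is asymptotically one centre per state.

**Theorem D.** *(a) Let $P$ be the lowest Landau level projection for field strength $2\pi$, so that $|\operatorname{Ch}(P)|=1$. For every $\alpha>1$, $\operatorname{Ran}P$ has an orthonormal basis $(\psi_\gamma)_{\gamma\in\alpha\mathbb Z^2}$ with*
$$\sup_\gamma\int|x-\gamma|^2\log(e+|x-\gamma|)\,|\psi_\gamma(x)|^2dx<\infty .$$

*(b) For general $P$, let $(f_n)$ be orthonormal in $\operatorname{Ran}P$, and let $a_n\in\mathbb R^2$. Assume that $\sup_n\int_{|x-a_n|>r}|f_n|^2\to0$ as $r\to\infty$, and that*
$$\#\{n:a_n\in\Omega\}=\operatorname{tr}(\chi P\chi)+o(\ell^2). \tag{12}$$
*Then for all $R\ge R_P$,*
$$\liminf_{\ell\to\infty}\frac1{|\Omega|}\sum_{a_n\in\Omega}\int_{|x-a_n|>R}|f_n|^2\ \ge\ \frac{c''|\operatorname{Ch}(P)|}{R^2}-\frac{C_P}{R^3},$$
*where $c''>0$ is absolute. In particular, if $\sup_n\int|x-a_n|^2|f_n|^2<\infty$, then $\operatorname{Ch}(P)=0$.*

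For a basis, $\operatorname{tr}(\chi P\chi)=\sum\|\chi f_n\|^2$. The estimates in the proof of Lemma 3 then show that (12) is automatic for periodic Wannier bases, and also when moments of some order $p>2$ are bounded.

*Proof.* (a) The map $f\mapsto e^{\pi iab}\langle f,\pi(a,b)\phi\rangle$ is a unitary from $L^2(\mathbb R)$ onto the lowest Landau level. It is the Bargmann transform multiplied by the Gaussian factor. The image of $f$ has squared modulus $\rho_f$. The formulas for the marginals of $\rho_f$ give
$$\int w(|z-\gamma|)\rho_f(z)\,dz\le C\|f\|_{w,\gamma}^2 .$$
Apply Theorem A with $w=1+r^2\log(e+r)$ and $\Lambda=\alpha\mathbb Z^2$.

(b) Let $F=\{n:a_n\in\Omega\}$ and $N=\#F$. Define $T\mathbf e_n=f_n$ for $n\in F$, and put $Q=TT^*$. Write $Z\approx Z'$ if $\|Z-Z'\|_2=o(\ell)$.

**Step 1: compression is almost multiplicative.** The kernel bound gives $\|P\chi\|_2=O(\ell)$ and $[P,\chi]\approx0$. It also gives $\sum_n\|\mathbf 1_Ef_n\|^2\le\|\mathbf 1_EP\|_2^2\le C|E|$ for measurable $E$. As in Lemma 3, the number of centres in a unit square is bounded, and $\sum_{n\in F}\|(1-\chi)f_n\|^2=o(\ell^2)$. By (12),
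$$\|Q-\chi P\|_2^2=\operatorname{tr}(\chi P\chi)-N+2\sum_{n\in F}\|(1-\chi)f_n\|^2=o(\ell^2).$$
Thus $Q\approx\chi P\approx P\chi$.

Let $\mathcal B$ be the set of bounded operators $Z=PZP$, independent of $\ell$, with $[Z,\chi]\approx0$. Since $\|[Z,\chi]\|_2\le C\ell\|Z\|$ whenever $Z=PZP$, the set $\mathcal B$ is norm closed. So it is a $C^*$-algebra with unit $P$. For $Z,Z'\in\mathcal B$ we have $[Z',Q]\approx0$, and hence
$$T^*ZZ'T\approx(T^*ZT)(T^*Z'T). \tag{13}$$

**Step 2: the commutator.** Let $W_j=e^{isX_j}$. Then $U=PW_1P$ and $V=PW_2P$ belong to $\mathcal B$. By the Schur test, in operator norm,
$$[W_j,P]=\big(is[X_j,P]+O(s^2)\big)W_j ,$$
and each $W_j$ commutes with $P$, $[X_1,P]$ and $[X_2,P]$ up to $O(s)$. For small $s$, the operators $U$ and $V$ are therefore invertible in $\mathcal B$, with inverses of norm at most $2$. Since $W_1$ and $W_2$ commute,
$$UV-VU=P\big[[W_1,P],[W_2,P]\big]P=-s^2\,\mathcal C\,VU+O(s^3).$$
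So $Z=UV(VU)^{-1}\in\mathcal B$ satisfies $Z=P-s^2\mathcal C+O(s^3)$.

**Step 3: the winding number.** Take $s=\delta/2R$ with $R$ large. Put $u=T^*UT=T^*W_1T$, $v=T^*VT=T^*W_2T$ and $z=T^*ZT$. Then $\|z-1\|\le\delta$. By (13), $uv-zvu\approx0$. As $N=O(\ell^2)$, this gives $\nu(uv-zvu)=o(\ell^2)$.

Next,
$$\operatorname{tr}\log z=-s^2\operatorname{tr}(Q\,\mathcal C\,Q)+O(s^3N),\qquad\operatorname{tr}(Q\,\mathcal C\,Q)=\operatorname{tr}(\chi\,\mathcal C\,\chi)+o(\ell^2),$$
where the second identity follows from $Q\approx\chi P\approx P\chi$.

Lemma 2, applied to $X_1$ and $X_2$, puts $u$ and $v$ in the form required by Lemma 1. That lemma gives
$$\Big(\frac{s^2|\operatorname{Ch}(P)|}{2\pi}-O(s^3)\Big)|\Omega|\le8C_0\sum_{n\in F}\int_{|x-a_n|>R}|f_n|^2+o(\ell^2).$$
This is the stated inequality.

Finally, multiply the inequality by $R^2$ and sum over $R=2^i$, as in (11). If the second moments are bounded, then the partial sums of $c''|\operatorname{Ch}(P)|-C_P2^{-i}$ are bounded above. Hence $\operatorname{Ch}(P)=0$. ∎
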